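\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IK}{\mathbb K}
\newcommand{\IN}{\mathbb N}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IA}{\mathbb A}
\newcommand{\IP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fn}{\mathfrak n}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\tU}{\widetilde U}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}

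\begin{document}
\title{Semistable reduction by weighted blowings-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a dominant morphism of smooth complete varieties in characteristic zero becomes semistable after finitely many weighted blowings-up of its source and target, with global smooth centres. The components of the new morphism are locally products of pairwise disjoint sets of coordinates; in particular, it is flat with reduced fibres. There is no restriction on dimension, the function fields are not extended, and all morphisms of a chain can be treated simultaneously. The combinatorial part of the proof shows that every piecewise-linear mapping becomes simplicial after stellar subdivisions of its source and target. For homeomorphisms, this is Alexander's conjecture, proved by Adiprasito and Pak.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
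\tableofcontents

\section{Introduction}\label{sec:intro}

This article concerns the simplest local form to which a morphism can be brought by blowing up its source and target. The usual goal is a monomial morphism. A monomial morphism, however, need not be flat, and its exponents can be arbitrarily complicated. We show that, if weights are allowed, one can globally reach the form
\[
x_j=\prod_{i\in I_j}u_i,\qquad z_l=v_l,
\]
where the sets $I_j$ are pairwise disjoint.

Weights are unavoidable in such a statement. The mapping $x=u^2$ already requires a root of $x$. Even flatness is out of reach of ordinary blowings-up, because a finite extension of two-dimensional function fields need not come from a finite morphism of smooth complete surfaces \cite{Ab}. Weighted blowings-up produce orbifolds, and the root constructions that they include are the global counterpart of power substitutions.

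Local monomialization is due to Cutkosky \cite{C1}, along a valuation. Belotto da Silva and Bierstone \cite{BB} proved it in algebraic, analytic and quasianalytic classes, and suggested that their techniques might serve for the global problem. They showed also that a real morphism of generic rank equal to the dimensions of its source and target becomes the identity, after local blowings-up and power substitutions. Our main theorem is a global algebraic version of the latter result, in every relative dimension. Global monomialization by ordinary blowings-up was proved by Cutkosky for morphisms of threefolds \cite{C2}.

Semistable reduction in arbitrary dimension was established in a weak form by Abramovich and Karu \cite{AK}, and then by Adiprasito, Liu and Temkin \cite{ALT}; see also \cite{ATWrel}. These theorems use an alteration of the target, and a modification of the source that is not given by blowing up smooth centres. If one asks only for \emph{some} birational model that is a semistable morphism of orbifolds, it can be derived from the toroidal model of \cite{AK}. The point of our theorem is that both the source and the target are reached by blowing up.

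For a birational map, this is the strong factorization problem \cite{AKMW}. Adiprasito and Pak \cite{AP} solved its weighted form for toric varieties, and Tschinkel and Zhang \cite{TZ} recently solved the unweighted form in dimension three. We do not settle the unweighted conjectures of Oda and Hironaka in higher dimension. Moreover, we do not bound the weights or confine the centres to the critical locus, and our semistable morphisms are not representable, in general.

\subsection{Semistable reduction theorems}
We work over an algebraically closed field $\IK$ of characteristic zero. An \emph{orbifold} is a smooth proper Deligne--Mumford stack with a dense open subscheme; for example, a smooth complete variety. A \emph{pair} $(X,D)$ is an orbifold with a simple normal crossings divisor, perhaps empty. Coordinates are understood in the \'etale sense, unless they are called formal.

\begin{definition}\label{def:blup}\emph{Weighted blowing-up.}
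A \emph{centre} on $(X,D)$ is a filtration of $\cO_X$ by ideals $\cI_n$, $n\geq0$, which is trivial outside a smooth, nowhere dense closed substack $C$, and has the following form near each point of $C$. There are coordinates in which $D$ is a union of coordinate hyperplanes and $C=V(t_1,\dots,t_k)$, and there are positive integers $a_i$, such that $\cI_n$ is generated by the monomials $t^b$ with $\sum a_ib_i\geq n$.

The \emph{weighted blowing-up} is the pair $(X',D')$, where $X'$ is the stack-theoretic Proj of $\bigoplus\cI_n$, and $D'$ is the reduced preimage of $D\cup C$ (see \cite{ATW,QR}). If all $a_i=1$, it is an ordinary blowing-up. If $k=1$, it is a root construction. A \emph{modification} will always mean a finite composite of weighted blowings-up.
\end{definition}

\begin{definition}\label{def:ss}\emph{Monomial and semistable morphisms.}
Write $\Omega_X:=\Omega^1_X(\log D)$. A morphism $\Phi:(X,D)\to(Y,E)$ with $\Phi^{-1}(E)\subset D$ is \emph{monomial} if $\Phi^*\Omega_Y\to\Omega_X$ is locally split injective. It is \emph{semistable} if, in addition, the divisor $\Phi^*E$ is reduced.
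\end{definition}

By \cite[\S4]{BB}, the first condition characterizes the dominant morphisms that are given by monomials in local coordinates. A semistable morphism can therefore be written locally as
\begin{equation}\label{eq:ss}
x_j=\prod_{i\in I_j}u_i\quad(j=1,\dots,p),\qquad z_l=v_l\quad(l=1,\dots,s),
\end{equation}
in coordinates $(u,v,w)$ and $(x,z)$, where $D=V(u_1\cdots u_r)$, $E=V(x_1\cdots x_p)$, and the $I_j$ are disjoint and nonempty. It is flat, with reduced fibres.

\begin{theorem}[Semistable reduction by weighted blowings-up]\label{thm:main}
Let $(X,D)$ and $(Y,E)$ be connected pairs, and let $\Phi:X\dashrightarrow Y$ be a dominant rational map. Then there are modifications $(X',D')\to(X,D)$ and $(Y',E')\to(Y,E)$ such that $\Phi$ induces a semistable morphism $(X',D')\to(Y',E')$.
\end{theorem}

\begin{theorem}[Simultaneous reduction of a chain]\label{thm:chain}
Let $X_m\dashrightarrow\cdots\dashrightarrow X_0$ be dominant rational maps of connected pairs. Then there are modifications $X_i'\to X_i$ such that every induced map $X_i'\dashrightarrow X_{i-1}'$ is a semistable morphism.
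\end{theorem}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item A generically finite dominant morphism of smooth complete varieties becomes finite and \'etale after weighted blowings-up of its source and target.
\item Two birational smooth complete varieties have a common iterated weighted blowing-up, compatible with the given birational map.
\item A smooth complete variety of dimension $n$ has an iterated weighted blowing-up which is the total space of a tower of $n$ families of nodal orbifold curves.
\end{enumerate}
\end{corollary}

\subsection{Stellar subdivision of a mapping}
A classical fact of piecewise-linear topology is that a piecewise-linear mapping of finite complexes is simplicial with respect to suitable subdivisions. To pass from monomial to semistable form, we need both subdivisions to be stellar.

\begin{theorem}[Alexander's conjecture for mappings]\label{thm:PL}
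Let $K$ and $L$ be finite geometric simplicial complexes, and let $\pi:|K|\to|L|$ be piecewise linear. Then there are iterated stellar subdivisions $K'$ of $K$ and $L'$ of $L$ such that $\pi:K'\to L'$ is simplicial.
\end{theorem}

The case of a homeomorphism is the theorem of \cite{AP}. We do not assume that theorem, but we borrow its central idea, which is to make a radial projection simplicial and then advance towards the centre of projection, one vertex at a time. Lemmas \ref{lem:lift} and \ref{lem:order} are forms of the ray-centric subdivisions and sheddings of \cite{AP}. What is new is that the statement for all mappings supports its own induction, since the radial projection is a mapping with target of lower dimension.

\begin{remark}\emph{Outline of the proof.}
Theorem \ref{thm:PL} is proved in Section \ref{sec:stellar}. To apply it, we choose a transcendence basis $y_1,\dots,y_n$ of $\IK(Y)$, and make both $X$ and $Y$ monomial over a model of $\IK(y_1,\dots,y_k)$, for $k=0,\dots,n$ in turn. Each step has the two parts introduced in \cite{BB}. We bring the next function to \emph{pre-monomial} form using logarithmic derivations tangent to the morphism (Section \ref{sec:premon}), and then remove a remainder by means of an algebraic relation (\S\ref{subsec:II}).

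To obtain global centres in the first part, we adapt the weighted invariant of Abramovich, Temkin and W{\l}odarczyk \cite{ATW} and McQuillan \cite{McQ} to a function modulo functions that are constant on the fibres; compare \cite{Q,ABTW} for ideals. The treatment of invariant ideals by flattening, in Section \ref{sec:stable}, follows an idea of \cite{ATWrel}. The second part is a version of Jung's method; compare \cite{dJ,AK}.
\end{remark}

\section{Stellar subdivision of a piecewise-linear mapping}\label{sec:stellar}

All fans are finite and simplicial. We use the same letter for a ray and for a generator of it. To \emph{star} a fan at a nonzero point of its support is to perform the star subdivision at that point, and a \emph{stellar subdivision} is the result of finitely many starrings. A sequence of starrings of a subfan can be performed on the whole fan. A mapping of fans is \emph{simplicial} if it maps every cone linearly onto a cone; in particular, each ray goes to a ray or to $0$.

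Theorem \ref{thm:PL} follows from the next statement, on taking cones over $K$ and $L$.

\begin{theorem}\label{thm:fans}
Let $\Sigma$, $\Theta$ be fans, and let $\pi:|\Sigma|\to|\Theta|$ be linear on the cones of some subdivision of $\Sigma$. Then there are stellar subdivisions $\Sigma'$, $\Theta'$ such that $\pi:\Sigma'\to\Theta'$ is simplicial. If the data are rational, all starrings can be made at rational points.
\end{theorem}

\begin{lemma}[Cutting]\label{lem:cut}
Given a fan $\Sigma$ and finitely many polyhedral cones $P_i$, there is a stellar subdivision in which each $P_i\cap|\Sigma|$ is the support of a subfan.
\end{lemma}

\begin{proof}
It is enough to arrange that a given linear form changes sign on no cone. If it changes sign on a $2$-dimensional cone, star at its zero in that cone. This lowers the number of such $2$-dimensional cones.
\end{proof}

\begin{lemma}[Lifting]\label{lem:lift}
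Let $\pi:\Sigma\to\Theta$ be simplicial and let $\Theta'$ be a stellar subdivision of $\Theta$. Then $\pi:\Sigma'\to\Theta'$ is simplicial for some stellar subdivision $\Sigma'$ of $\Sigma$.
\end{lemma}

\begin{proof}
We can assume that $\Theta'$ is obtained by starring at a point $p$ in the relative interior of a cone $\tau$, $\dim\tau\geq2$. Let $\tau_1,\dots,\tau_n$ be the cones of $\Sigma$ that map isomorphically onto $\tau$. Star successively at the points $p_i\in\tau_i$ over $p$. Since no $\tau_i$ contains another, each $\tau_i$ is still a cone when its turn comes.

Let $\sigma'$ be a cone of the resulting fan, contained in $\sigma\in\Sigma$. The old rays of $\sigma'$ span a face of $\sigma$ which contains no $\tau_i$, so their images omit some ray of $\tau$. Any new ray of $\sigma'$ maps to $p$, and can occur only if $\tau$ is a face of $\pi(\sigma)$. Hence $\pi(\sigma')\in\Theta'$.
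\end{proof}

\begin{lemma}[Ordering the rays]\label{lem:order}
Let $W$ be a fan whose support is a pointed convex cone $P$ of dimension $d\geq2$, and let $q$ be a ray of $W$ in the relative interior of $P$. Assume that the projection along $q$ is a simplicial mapping of $W$ onto a fan $\overline W$, and that the maximal cones of $W$ are the maximal domains of linearity of a convex function $\psi$.

Then we can assign to each ray $v$ of $W$ a value $t(v)\in\IR\cup\{\infty\}$ and, if $t(v)<\infty$, a ray $v^+$ of $W$ in the relative interior of $\langle v,q\rangle$, so that every $\tau\in W$ has the following properties.
\begin{enumerate}
\item If $t=\infty$ on all rays of $\tau$, then $\langle\tau,q\rangle\in W$.
\item Otherwise, $\langle\tau,v^+\rangle\in W$ for any ray $v$ of $\tau$ at which $t$ is smallest.
\end{enumerate}
\end{lemma}

\begin{proof}
The preimage of a ray of $\overline W$ is a $2$-dimensional cone, subdivided by consecutive rays $v_0,\dots,v_m,q$ of $W$. For $i<m$, set $v_i^+=v_{i+1}$, and let $t(v_i)$ be the derivative of $\psi$ in the direction $q$ on $\langle v_i,v_{i+1}\rangle$. Set $t(v_m)=t(q)=\infty$.

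Fix a maximal cone $\beta$ of $\overline W$. A maximal cone of $W$ over $\beta$ either contains $q$, or has exactly one pair of rays $v,v^+$ with the same projection. A line parallel to $q$, over an interior point of $\beta$, passes through all these cones in some order $\sigma_1,\dots,\sigma_n$, and only $\sigma_n$ contains $q$. For $i<n$, the line leaves $\sigma_i$ through the facet opposite to the lower ray $v$ of the pair. Thus $\sigma_{i+1}$ contains all rays of $\sigma_i$ except $v$, and $t(v)$ is the slope of $\psi$ along the line in $\sigma_i$. These slopes increase strictly with $i$. All rays of $\sigma_n$ have $t=\infty$.

Given $\tau$, choose $\beta$ and $i$ such that $\tau\subset\sigma_i$, and take the largest such $i$. If $i=n$, we are in case (1). Otherwise, the ray $v$ lost on leaving $\sigma_i$ is a ray of $\tau$. The other rays of $\tau$ are lost later or never, so $v$ is the only minimum of $t$ on $\tau$, and $\langle\tau,v^+\rangle$ is a face of $\sigma_i$.
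\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fans}]
We argue by induction on $\dim\Theta$, the case $\dim\Theta=0$ being trivial. By Lemma \ref{lem:cut}, we can assume that $\pi$ maps each cone of $\Sigma$ linearly into a cone of $\Theta$. Every cone of $\Sigma$ is then spanned by rays that map to $0$, together with a cone of the subfan on which $\pi$ vanishes only at the origin. It is enough to treat that subfan. So we assume that $\pi^{-1}(0)=\{0\}$, and make a second induction on the number of cones of $\Sigma$.

Let $\sigma\neq\{0\}$ be a maximal cone, and let $\Sigma_0=\Sigma\setminus\{\sigma\}$. By induction, there are stellar subdivisions such that $\Sigma_0'\to\Theta'$ is simplicial. By Lemma \ref{lem:lift}, we are free to replace $\Theta'$ by any further stellar subdivision. If $\sigma$ is a ray, it only remains to star $\Theta'$ at its image. Assume that $\dim\sigma\geq2$.

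Choose $g$ in the relative interior of $\sigma$. If we star $\Sigma$ at $g$ \emph{first}, and then perform the starrings that produce $\Sigma_0'$, we get
\[
\Sigma_0'\cup(g*A),
\]
where $A$ is the subfan of $\Sigma_0'$ supported on the boundary of $\sigma$, and $g*A$ is its join with $g$. This description remains valid however far we subdivide $\Sigma_0'$.

Set $P=\pi(\sigma)$ and $q=\pi(g)$. If $\dim P=1$, we are done. Otherwise, we subdivide $\Theta'$ so that $P$ is the support of a subfan $W$ having $q$ as a ray. The projection of $W$ along $q$ takes values in a vector space of dimension less than $\dim\Theta$, which we equip with any complete fan. By the first induction, this projection becomes simplicial after further starrings of $W$, and hence of $\Theta'$. We lift all these starrings to $\Sigma_0'$.

Now $P$ lies in one cone of $\Theta$. A stellar subdivision of a cone admits a strictly convex piecewise-linear function: at each starring, slightly lower the value at the new ray. So Lemma \ref{lem:order} applies to $W$.

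From now on, $\Sigma_0'$ and $\Theta'$ stay fixed. We modify the subdivision of $\sigma$, preserving the property that every cone in $\sigma$ not containing $g$ maps onto a cone of $W$. Let $A$ continue to denote the link of $g$. Suppose that $t\circ\pi$ is finite on some ray of $A$. Choose a ray $a$ of $A$ at which it is smallest, set $v=\pi(a)$, and star at the point $a^+\in\langle a,g\rangle$ over $v^+$. The new cones not containing $g$ are faces of cones $\langle\alpha,a^+\rangle$, where $a\in\alpha\in A$. By Lemma \ref{lem:order}(2), the image $\langle\pi(\alpha),v^+\rangle$ of the latter belongs to $W$, so the property is preserved.

In the link, $a$ has been replaced by $a^+$, whose image is closer to $q$. The process therefore stops. At that stage, $t\circ\pi=\infty$ on all rays of $A$, and the cones of $g*A$ map onto cones of $W$, by Lemma \ref{lem:order}(1). If the data are rational, all points used can be chosen rational.
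\end{proof}

\begin{corollary}\label{cor:fanchain}
All mappings of a chain $\Sigma_m\to\cdots\to\Sigma_0$ of piecewise-linear mappings can be made simultaneously simplicial by stellar subdivisions.
\end{corollary}

\begin{proof}
Treat the mappings from left to right. At each stage, lift the new starrings through the mappings already treated, by Lemma \ref{lem:lift}.
\end{proof}

\section{Weighted blowings-up and monomial morphisms}\label{sec:blup}

A \emph{chart} of a pair $(X,D)$ is a smooth morphism $U\to X$ from a scheme of finite type, with the induced divisor. Points are closed points. A \emph{monomial} is a unit times a Laurent monomial in local equations of the components of $D$.

\subsection{Local formulas}
Over a chart $U$ with coordinates as in Definition \ref{def:blup}, the weighted blowing-up is $[\tU/\Gm]$, where
\begin{equation}\label{eq:cob}
\tU=\Spec\cO_U[s,t_1',\dots,t_k']/(t_i-s^{a_i}t_i')\ \setminus\ V(t_1',\dots,t_k'),
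\end{equation}
and $s$, $t_i'$ have weights $-1$, $a_i$ (see \cite{QR,W}). Thus $\tU$ is a chart of $X'$, with exceptional divisor $V(s)$. The pull-back of $\Omega_{X'}$ consists of the logarithmic forms on $\tU$ that annihilate the generator of the action. Consequently, if $\ep$ is a local equation of the exceptional divisor, then we get a basis of $\Omega_{X'}$ from the coordinate basis of $\Omega_X$ by the substitution
\begin{equation}\label{eq:forms}
dt_i\ \longmapsto\ \ep^{-a_i}\,dt_i\qquad\text{for each $t_i$ which is not an equation of a component of $D$.}
\end{equation}

A weighted blowing-up is \emph{combinatorial} if all $t_i$ are equations of components of $D$. It then preserves logarithmic forms.

We use two standard facts. First, a generically trivial ideal on a pair can be made principal and monomial by ordinary blowings-up; the algorithm is functorial \cite{BM}, so it applies to orbifolds. Secondly, ideals generated by monomials can be made principal by ordinary combinatorial blowings-up. This applies also to finitely many such ideals given only on charts, because their exponents define finitely many monomial ideals on $X$.

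\subsection{Derivations tangent to a monomial morphism}
Let $\pi:(X,D)\to(B,E)$ be monomial. The cokernel $\Omega_{X/B}$ of $\pi^*\Omega_B\to\Omega_X$ is locally free, and its dual $\De$ is the sheaf of logarithmic derivations that annihilate the functions on $B$. We use the same notation on any chart. By \cite[\S\S4,\,5]{BB}, at each point there are \emph{adapted coordinates} $(u,v,w)$, in which $D=V(u_1\cdots u_r)$ and $\De$ is generated by
\begin{equation}\label{eq:gens}
\frac{\p}{\p w_l}\quad\text{for all }l,\qquad\qquad \sum_i\lambda_iu_i\frac{\p}{\p u_i}\quad\text{for }\lambda\in\Lambda,
\end{equation}
where $\Lambda$ is a linear subspace of $\IQ^r$. The $w_l$ are called \emph{free}. They can be replaced by any functions that complete $(u,v)$ to a coordinate system.

An ideal is \emph{stable} if $\De$ preserves it. At the origin, $(u,v)$ is the largest proper stable ideal. Its zero set is the \emph{leaf} through the point.

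If each $t_i$ of a centre is either a free coordinate or one of the $u_i$, then $X'\to B$ is again monomial, by \eqref{eq:forms}.

\begin{definition}\label{def:bc}
A \emph{base change} of $\pi$ is a monomial morphism $\pi':X'\to B'$ lifting $\pi$, where $\sigma:X'\to X$ and $B'\to B$ are modifications and $\sigma^*\Omega_{X/B}=\Omega_{X'/B'}$. Equivalently, the last condition is $\sigma^*\De=\De'$.
\end{definition}

For example, a combinatorial weighted blowing-up of $X$ is a base change, with $B'=B$.

\begin{lemma}[Lifting a modification of the target]\label{lem:bc}
Every modification $B'\to B$ is part of a base change of $\pi$. If it consists of ordinary blowings-up, then so can $X'\to X$.
\end{lemma}

\begin{proof}
It is enough to consider one connected centre $(\cI_n)$. It is given locally by equations $x_j$ of components of $E$, with weights $b_j$, and other coordinates $y_i$, with weights $a_i$. Since $\pi$ is monomial, the functions $v_i=y_i\circ\pi$ and the equations of the components of $D$ are part of a coordinate system, at any point over the centre. If there are no $x_j$, we blow up the centre given by the $v_i$ with weights $a_i$.

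Otherwise, after root constructions along $D$ and combinatorial blowings-up, we can assume that the divisors of the $x_j\circ\pi$, divided by $b_j$, are integral and have a minimum at each point. (No roots are needed if all $b_j=1$.) Write the minimum as $\sum\beta_lD_l$. If $\beta_l>0$, the filtration $\sum_k u_l^k\,\cI_{n-k}\cO_X$ is a global centre, given by the $v_i$ with weights $a_i$ and $u_l$ with weight $1$. Blow it up, and replace $v_i$ and $x_j\circ\pi$ by their quotients by $\ep^{a_i}$ and $\ep^{b_j}$. Near their common zeros, the new functions have the same form as before, with the exceptional divisor in place of $D_l$ and with $\beta_l$ lowered by one. After $\sum\beta_l$ steps, no common zeros remain.

In either case, let $e$ be the product of the exceptional equations of the blowings-up whose centres involve the $v_i$ or the $u_l$ as above. The functions $v_i/e^{a_i}$ and $(x_j\circ\pi)/e^{b_j}$ are regular and have no common zero, so they define a morphism of pairs $X'\to B'$. By repeated use of \eqref{eq:forms}, $\Omega_{X'}$ is generated by $\sigma^*\Omega_X$ and the forms $e^{-a_i}dv_i$, and the latter come from $\Omega_{B'}$. So $\sigma^*\Omega_{X/B}\to\Omega_{X'/B'}$ is surjective. It is generically bijective and its source is locally free, so it is bijective. In particular, $\Omega_{X'/B'}$ is locally free, and $\pi'$ is monomial.
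\end{proof}

\subsection{From monomial to semistable form}

\begin{proposition}\label{prop:toric}
A chain of monomial morphisms $X_m\to\cdots\to X_0$ lifts to a chain of semistable morphisms, after combinatorial weighted blowings-up of the $X_i$.
\end{proposition}

\begin{proof}
To a pair $(X,D)$ with components $D_i$, $i\in I$, we attach the fan in $\IR^I$ whose cones are spanned by the sets of basis vectors $e_i$ for which the $D_i$ have a common point. A morphism of pairs $\pi:(X,D)\to(B,E)$ gives a linear mapping of fans, $e_i\mapsto(\ord_{D_i}\pi^*E_j)_j$.

We regard each ray as marked by its vector $e_i$. Blowing up an intersection of divisors $D_i$ with weights $a_i$ corresponds to starring at the new marked vector $\sum a_ie_i$. A root construction multiplies a marked vector by a positive integer. Let $B'\to B$ be a composite of such operations, with marked vectors $e_\rho\in\IN^J$, $\rho\in J'$. By iterating \eqref{eq:cob}, we get the usual toric description
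\[
B'=B\times_{[\IA^{J}/\Gm^{J}]}[O/\Gm^{J'}],
\]
where $O\subset\IA^{J'}$ consists of the points whose vanishing coordinates index a cone (cf.\ \cite{BCS}). Therefore, to lift a morphism $\pi:X'\to B$ to $B'$, it is enough to give effective divisors $G_\rho$ on $X'$ such that $\pi^*E_j=\sum_\rho(e_\rho)_jG_\rho$, and such that the $G_\rho$ through any point index a cone. The $G_\rho$ are then the pull-backs of the divisors of $B'$.

Apply Corollary \ref{cor:fanchain} to the fans of the $X_i$, using rational points. Each ray now maps to a ray of the next fan or to $0$, so the rays form a forest. At the root of each tree, choose a sufficiently divisible multiple of the marked vector. Its preimages on the other rays of the tree are integer multiples of their marked vectors. After root constructions, every marked vector thus maps to a marked vector or to $0$.

For each morphism of the chain, let $G_\rho$ be the sum of the divisors whose marked vectors map to $e_\rho$. These $G_\rho$ define a lift, and $\sum G_\rho$ is reduced. The lift is monomial because logarithmic forms have not changed.
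\end{proof}

\section{Principalization of a stable ideal}\label{sec:stable}

In this section and the next, $\pi:(X,D)\to(B,E)$ is monomial, and $B$ admits a birational morphism to a projective variety $B_0$. We do not assume that $X$ is connected.

A \emph{slice} is a closed subscheme $H$ of a chart, defined locally by some of the free coordinates, perhaps none. Then $H\to B$ is monomial, and we write $\De_H$ for its sheaf of tangent derivations. After a base change, $H'=H\times_XX'$ is again a slice, and $\De_{H'}$ is the pull-back of $\De_H$.

\begin{proposition}\label{prop:stable}
Let $H$ be a connected slice, and let $\fn\subset\cO_H$ be a nonzero stable ideal. Then there is a base change such that $\fn\cO_{H'}$ is principal and monomial.
\end{proposition}

\begin{proof}
Let $H_1$ be the normalized blowing-up of $\fn$. By the flattening theorem \cite[I.5.2.2]{RG}, the strict transform of $H_1$ is flat over some blowing-up $B_0'$ of $B_0$. Choose a sequence of ordinary blowings-up $B'\to B$ such that $B'$ maps to $B_0'$, and such that $E'$ contains the preimage of the image in $B$ of each nondominant component of $V(\fn\cO_{H_1})$. Lift it by Lemma \ref{lem:bc}, using ordinary blowings-up.

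Let $H^\sharp$ be the fibre product of $H$ and $B'$ over $B$ in the category of fine saturated logarithmic stacks. It is a scheme, finite over the ordinary fibre product. It is logarithmically smooth over $B'$, so it is normal and birational to $H$ \cite{K}. The natural morphism $H'\to H^\sharp$ induces an isomorphism of logarithmic forms, because it does so for the forms relative to $B'$.

Let $H_1^\sharp$ be the normalized blowing-up of $\fn\cO_{H^\sharp}$. It is finite over the pull-back to $B'$ of the flat strict transform of $H_1$. Its fibres over $B'$ therefore have dimension at most $\dim H-\dim B$. Let $\Gamma$ be a prime divisor of $H_1^\sharp$ on which $\fn$ vanishes. Then $\Gamma$ dominates either $B'$ or a divisor of $B'$. By the choice of $E'$, such a divisor is a component of $E'$.

Sections of $\De_H$ preserve $\fn$, so they lift to its blowing-up, and then to the normalization \cite{S}. In characteristic zero, they preserve each component $\Gamma$ of the zero set of $\fn$. Hence the centre of $\ord_\Gamma$ on $H'$ is invariant under $\De_{H'}$. Over a point lying on at most one component of $E'$, each stratum of $H'$ maps submersively to a stratum of $B'$, and $\De_{H'}$ spans the tangent spaces of the fibres of this mapping. It follows that the centre of $\ord_\Gamma$ is the closure of a stratum.

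The same argument applies after blowing up that centre. By Zariski's lemma \cite[Lemma 2.45]{KM}, repeated blowing up of centres extracts $\Gamma$. So $\Gamma$ is a component of the divisor on a combinatorial modification of $H'$. In particular, no logarithmic derivation of $H^\sharp$ lowers $\ord_\Gamma$.

The integral closure $\bar\fn$ of $\fn\cO_{H^\sharp}$ is defined by the inequalities $\ord_\Gamma\geq\ord_\Gamma\fn$, for all such $\Gamma$. It is thus preserved by \emph{all} logarithmic derivations, and the same is true of $\bar\fn\cO_{H'}$. An ideal with this property on a smooth pair is generated by monomials \cite[\S5]{BB}. We make it principal by combinatorial blowings-up of $X'$. It then coincides with the pull-back of $\fn$, over which it is integral.
\end{proof}

\section{Pre-monomial form}\label{sec:premon}

Let $f$ be a regular function on $X\setminus D$, and let $\De f$ denote the fractional ideal formed by the $\de f$, $\de\in\De$. Following \cite{BB}, we call $f$ \emph{pre-monomial} if $\De f$ is everywhere generated by a monomial.

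\begin{theorem}\label{thm:premon}
Suppose that $\De f\neq0$ on every component of $X$. Then there are modifications of $X$ and $B$ after which $\pi$ is monomial and $f$ is pre-monomial.
\end{theorem}

Let $\cJ$ be the smallest stable fractional ideal containing $\De f$. Its formation commutes with base change. By Proposition \ref{prop:stable}, applied on finitely many charts after clearing poles, we can assume that $\cJ$ is locally generated by a monomial $m$. We then say that $f$ is \emph{prepared}. A point is \emph{bad} if $\De f\neq\cJ$ there. We have to remove the bad points.

\subsection{Admissible valuations}

\begin{lemma}\label{lem:dec}
If $\De f\subset(m)$ at a point, where $m$ is a monomial, then, in an \'etale neighbourhood,
\begin{equation}\label{eq:dec}
f=g+mF,\qquad \De g=0,
\end{equation}
where $F$ is regular and $g$ has poles only on $D$.
\end{lemma}

\begin{proof}
Take $m=u^\gamma$ in adapted coordinates. Let $g$ be the sum of the terms of the expansion of $f$ that are not divisible by $u^\gamma$. The generators \eqref{eq:gens} preserve exponents in $u$, so $\De g=0$. The series $f-g$ is obtained by deleting, for each $i$ in turn, the finitely many powers of $u_i$ below $u_i^{\gamma_i}$. This operation preserves algebraic series.
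\end{proof}

A \emph{test valuation} $\nu$ at a point $x$ of a chart is a weighted order function on $\widehat\cO_x$ with respect to formal adapted coordinates. The coordinates $u_i$, $v_i$ may have any weights in $[0,\infty]$. The free coordinates have finite weights, which we order as $c_1\geq c_2\geq\cdots\geq0$. We extend this sequence by zeros, call it the \emph{weight sequence} of $\nu$, and order weight sequences lexicographically.

We say that $\nu$ is \emph{admissible} (for $m$) if there is a formal decomposition \eqref{eq:dec} with $\nu(F)\geq1$. We will use two simple observations.

\smallskip\noindent
(a) If $\nu(h)\geq\nu(w_l)$, $h(x)=0$ and $\p h/\p w_l$ is a unit, then $\nu$ has the same description after $w_l$ is replaced by $h$. Indeed, the automorphism $w_l\mapsto h$ maps each ideal $\{\nu\geq t\}$ into itself, and hence onto itself by Noetherianity.

\smallskip\noindent
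(b) If all free coordinates have weight zero, then $\De$ does not lower $\nu$, and $\nu$ is admissible if and only if $\nu(m^{-1}\De f)\geq1$. For the ``if'' direction, let $g$ be the sum of the terms of $f$ annihilated by $\De$. Every other term occurs in the image of $f$ under some generator \eqref{eq:gens}, up to a nonzero constant and perhaps a factor $w_l$.

\begin{definition}\label{def:contact}\emph{Contact system.}
Let $1>c_1\geq\cdots\geq c_k>0$ be rational numbers, $k\geq1$. A \emph{contact system of weight} $c=(c_1,\dots,c_k)$ on a chart $U$ consists of a monomial $m$ such that $\De f\subset(m)$, regular functions $h_1,\dots,h_k$, and commuting derivations $\p_1,\dots,\p_k\in\De$, with the following properties.
\begin{enumerate}
\item $\p_im=0$, and $(\p_ih_j)$ is the identity matrix.
\item Say that $\de\in\De$ has \emph{type} $i$ if it annihilates $m,h_1,\dots,h_{i-1}$. Then each $h_j$ can be written
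\[
h_j=m^{-1}\de_1\cdots\de_qf,
\]
where $\de_1,\dots,\de_q$ have types $i_1,\dots,i_q\leq j$, and $c_{i_1}+\cdots+c_{i_q}=1-c_j$.
\end{enumerate}
\end{definition}

A contact system pulls back under a base change. It also pulls back, \'etale locally, under a smooth morphism of charts.

\begin{lemma}[Semicontinuity and uniqueness]\label{lem:unique}
Suppose that $U$ has a contact system of weight $c$. Let $\nu$ be an admissible valuation at any point $x\in U$, with weight sequence $c'$. Then $c'\geq c$. If $c'=c$, then all $h_j$ vanish at $x$, and we can take $w_j=h_j$, $j\leq k$, in the definition of $\nu$.
\end{lemma}

\begin{proof}
Let $j\leq k$. Assume that $c_l'=c_l$ and $w_l=h_l$ for $l<j$, and that $c_j'\leq c_j$. A derivation of type $i\leq j$ is a combination of the generators \eqref{eq:gens} that involves $\p/\p w_l$ only for $l\geq i$. It therefore lowers $\nu$ by at most $c_i'$. Choose \eqref{eq:dec} with $\nu(F)\geq1$. Since $q\geq1$, we have $h_j=\de_1\cdots\de_qF$, so that
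\[
\nu(h_j)\geq1-(c'_{i_1}+\cdots+c'_{i_q})\geq c_j>0.
\]
In particular, $h_j(x)=0$. On the other hand, $\p_j$ has type $j$ and $\p_jh_j=1$, so $h_j$ has a linear term in some $w_l$, $l\geq j$. Thus $\nu(h_j)\leq c_l'\leq c_j'$. All these inequalities are equalities. By (a), we can replace $w_l$ by $h_j$, and renumber so that $l=j$. The lemma follows by induction on $j$.
\end{proof}

\begin{lemma}[Existence]\label{lem:exist}
Suppose that $f$ is prepared and $x$ is a bad point. Then some \'etale neighbourhood of $x$ has a contact system with $(m)=\cJ$, whose weight $c(x)$ is the weight sequence of an admissible valuation at $x$. In bounded dimension, the set of all possible $c(x)$ contains no infinite strictly increasing sequence.
\end{lemma}

\begin{proof}
Write \eqref{eq:dec} with $m=u^\gamma$. The ideal $m^{-1}\De f$ is generated by the $\p F/\p w_l$ and the functions $\sum\lambda_i(u_i\,\p F/\p u_i+\gamma_iF)$, $\lambda\in\Lambda$. They all vanish at $x$. If $F(x)\neq0$, it follows that $\De m=0$, and we move $F(x)m$ into $g$. So we can assume that the restriction $\bar F$ of $F$ to the leaf has order at least $2$. Moreover, $\bar F\neq0$, since otherwise $\cJ\subset m\cdot(u,v)$.

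Suppose that $c_l$ and $h_l=w_l$ have been defined for $l<j$. Let $c_j\geq0$ be the least number such that $\bar F$ has weighted order $\geq1$ for the weights $(c_1,\dots,c_{j-1},c_j,\dots,c_j)$. Then $c_1\leq1/2$ and, inductively, $c_j\leq c_{j-1}$. If $c_j=0$, we stop, with $k=j-1$. Otherwise,
\begin{equation}\label{eq:cj}
c_j=\Big(1-\sum_{l<j}b_lc_l\Big)\Big/\sum_{l\geq j}b_l
\end{equation}
for some monomial $w^b$ of $\bar F$, because only finitely many positive numerators are possible. Renumber so that $b_j>0$, let $b'$ be obtained from $b$ by lowering $b_j$ by one, and set
\[
h_j=m^{-1}(\p/\p w)^{b'}f=(\p/\p w)^{b'}F.
\]
This has the form required in Definition \ref{def:contact}(2), where $\p/\p w_l$ is given the type $\min(l,j)$. On the leaf, $h_j$ has weighted order $c_j$ and a linear term in $w_j$. By (a), we can replace $w_j$ by $h_j$ and continue.

At the end, let $\p_j=\p/\p w_j$ in the final coordinates. The valuation with weight sequence $(c_1,\dots,c_k)$, and weight $\infty$ on $u$ and $v$, is admissible. The last assertion holds because, by \eqref{eq:cj}, once $c_1,\dots,c_{j-1}$ are fixed, there are only finitely many possible $c_j$ above any positive bound.
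\end{proof}

By the two lemmas, $c(x)$ is the least weight sequence of an admissible valuation at $x$, and it does not depend on the chart. The bad locus is covered by finitely many charts with contact systems, so $c(x)$ attains a minimum $c$ there, on a closed set $Z$. If an admissible valuation at a point has first weight less than $1$, then it is positive on $m^{-1}\De f$, and the point is bad. So $Z$ is the set of all points having an admissible valuation with weight sequence $c$.

To prove Theorem \ref{thm:premon}, it is now enough to find modifications after which $\pi$ is monomial, $f$ is prepared, and $c(x)>c$ at every bad point.

\subsection{The centre}
Let $U$ be a chart with a contact system of weight $c$, where $(m)=\cJ$, and let $H$ be the slice $V(h_1,\dots,h_k)$. For each $b\in\IN^k$ with $b\cdot c<1$, let $\fn_b\subset\cO_H$ be the smallest stable ideal containing
\[
m^{-1}\p^bf|_H\quad\text{if }b\neq0,\qquad\qquad m^{-1}\De_H(f|_H)\quad\text{if }b=0.
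\]
These ideals commute with base change.

At $x\in H$, the derivations $\p_j$ give a decomposition $\widehat\cO_x=\widehat\cO_{H,x}[\![h]\!]$, compatible with $D$ and $\pi$. Let $\nu_H$ be a test valuation of $H$ which is zero on the free coordinates, and extend it to $\nu$ by giving $h_j$ the weight $c_j$. Expanding $f$ in powers of $h$, and applying (b) on $H$, we see that
\begin{equation}\label{eq:crit}
\nu\text{ is admissible}\iff\nu_H(\fn_b)\geq1-b\cdot c\ \text{ whenever }b\cdot c<1.
\end{equation}
Admissibility is preserved if the weights of $u$ and $v$ are raised to $\infty$, and a stable ideal vanishes at $x$ if and only if it vanishes on the leaf. By Lemma \ref{lem:unique} and \eqref{eq:crit}, therefore,
\begin{equation}\label{eq:Z}
Z|_U=\bigcap_bV(\fn_b)\subset H.
\end{equation}

Cover $Z$ by finitely many such charts. By Proposition \ref{prop:stable}, after a base change each $\fn_b$ is locally either zero or generated by a monomial $u^{\beta_b}$. After combinatorial blowings-up, we can also assume that, at each point, the vectors $\beta_b/(1-b\cdot c)$ are totally ordered componentwise. Let $\beta$ be the smallest of them. These base changes keep $f$ prepared and create no bad points over points that were not bad. Since contact systems pull back, they do not lower $c(x)$.

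Now $Z$ is locally $V(h,u^\beta)$, or $V(h)$ if all $\fn_b$ are zero. Hence an irreducible component $C$ of $Z$ is smooth, and is locally either $V(h,u_i)$ with $\beta_i>0$, or $V(h)$. At a point of $C$, let $\nu_C$ be the test valuation with weight $c_j$ on $h_j$, weight $\theta=1/\beta_i$ on $u_i$ in the first case, and weight zero on all other coordinates. It is admissible, by \eqref{eq:crit}.

The valuation $\nu_C$ does not depend on the contact system. Indeed, by Lemma \ref{lem:unique} and \eqref{eq:crit}, $\theta$ is the least weight of $u_i$ for which there is an admissible valuation of this kind. By Lemma \ref{lem:unique} again, the valuation defined by a second contact system can be written using the functions $h_j$ of the first.

Let $N$ be a common denominator of $\theta$ and the $c_j$. The ideals $\cI_n=\{\nu_C\geq n/N\}$ are generated on each chart by monomials in $h$ and $u_i$. On overlaps, they agree in the completion at every point of $C$. They therefore define a global centre supported on $C$.

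\subsection{Proof of Theorem \ref{thm:premon}}
Let $X'\to X$ be the weighted blowing-up of this centre. Then $X'\to B$ is monomial. We use the chart $\tU$ of \eqref{eq:cob}, where
\[
h_j=s^{Nc_j}h_j',\qquad u_i=s^{N\theta}u_i'
\]
(the second equation is omitted if $C=V(h)$). Set $m'=s^Nm$. Since $\nu_C$ is admissible, $f-g$ is divisible by $m'$ for a suitable formal $g$ with $\De g=0$. Hence $\De'f\subset(m')$.

Extend derivations to $\tU$ by letting them annihilate $s$. If $\de$ has type $l$, then $s^{Nc_l}\de$ is a regular section of $\De'$ which annihilates $m',h_1',\dots,h_{l-1}'$. Dividing the formula for $h_j$ by $s^{Nc_j}$, we get
\[
h_j'=(m')^{-1}(s^{Nc_{i_1}}\de_1)\cdots(s^{Nc_{i_q}}\de_q)f.
\]
Thus $m'$, the $h_j'$ and the $s^{Nc_j}\p_j$ form a contact system of weight $c$ on all of $\tU$.

It follows that $f$ is still prepared, with $\cJ'=(m')$. For otherwise $(m')^{-1}\cJ'$ would vanish on some leaf. By (b), there would be an admissible valuation with weight sequence zero, contrary to Lemma \ref{lem:unique}.

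The same lemma shows that $c(x')\geq c$ at every bad point, and that the set $Z'$ where equality holds lies in $H'=V(h')$. If $C=V(h)$, then $H'$ is empty. Otherwise, $u_i'$ is a unit on $H'$, the morphism $H'\to H$ is monomial, and the definitions give
\[
\fn_b'=s^{-N(1-b\cdot c)}\,\fn_b\cO_{H'}.
\]
These ideals are again monomial or zero, and ordered as before. In the new vector $\beta'$, the exponent of $s$ is $N\theta\beta_i-N=0$, and the exponents of the $u_l$, $l\neq i$, are unchanged. By \eqref{eq:Z}, the components of $Z'$ are the strict transforms of the components of $Z$ other than $C$.

We repeat the construction with the remaining components. After finitely many steps, $c(x)>c$ at every bad point. By the last assertion of Lemma \ref{lem:exist}, finitely many such rounds remove all bad points. \qed

\section{Proof of semistable reduction}\label{sec:proof}

\subsection{Adding a component to a monomial morphism}\label{subsec:II}

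\begin{proposition}\label{prop:II}
Let $\pi:(X,D)\to(B,E)$ be monomial, with $B$ connected, and let $f$ be pre-monomial. Then there are modifications $X'$ of $X$ and $B^+$ of $B\times\IP^1$ such that $(\pi,f)$ induces a monomial morphism $X'\to B^+$.
\end{proposition}

Here $B\times\IP^1$ has the divisor $(E\times\IP^1)\cup(B\times\{\infty\})$. We write $t$ for the coordinate of $\IP^1$, and $m$ for a local generator of $\De f$.

\begin{proof}
\emph{Step 1. A relation.} By Lemma \ref{lem:dec}, there are finitely many \'etale charts covering $X$, on each of which we have a function $g$ with $\De g=0$ and $m\mid f-g$. Each $g$ is algebraic over $\IK(B)$. Choose a monic separable polynomial $P\in\IK(B)[t]$ that vanishes at $0$ and at all these $g$.

After a base change, the coefficients of $P$ are regular and its discriminant is invertible on $B\setminus E$. By Abhyankar's lemma, after a further base change given by root constructions along $E$, the roots $g_j$ of $P$ are defined \'etale locally on $B$, with poles only on $E$. The differences $g_j-g_l$, $j\neq l$, are then monomials. After combinatorial blowings-up of $X$, these differences and $m$ are totally ordered by divisibility at each point. Consequently:
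\begin{itemize}
\item[$(*)$] at each point, every $f-g_j$ is a monomial or is divisible by $m$, and at least one is divisible by $m$.
\end{itemize}
The target $B$ will not change again.

\smallskip
\emph{Step 2. Separating the roots.} Let $V$ be the closure of $\{P(f)=0\}\setminus D$. Near a point $x$, it is the union of the hypersurfaces $V(F_j)$, taken over those $j$ for which $F_j=(f-g_j)/m$ is regular and vanishes at $x$. Since $\De(mF_j)=(m)$, each such $F_j$ is a free coordinate.

Let $\mu$ be the largest number of branches of $V$ at a point, and suppose that $\mu\geq2$. The locus with $\mu$ branches is locally $V(F_j,u^\beta)$, where $u^\beta$ generates the ideal of the differences $F_j-F_l$ of these branches. Blow up one of its irreducible components, locally $V(F_j,u_i)$, and let $\ep$ be an equation of the exceptional divisor. The morphism to $B$ remains monomial.

We can take $m$ to be a function of $u$ alone. The derivation $\ep\,\p/\p F_j$ lies in $\De'$, by \eqref{eq:forms}, and $\ep$ divides the equations of all the branches. Hence $\De'f=(m\ep)$, and $(*)$ still holds. Either the chosen component disappears, or it is replaced by one with exponent $\beta_i-1$. The exponents of the other components are unchanged. After finitely many steps $\mu$ drops, so we can assume that $\mu\leq1$.

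Now $V$ is smooth and is locally defined by a free coordinate $F_j$. We add it to $D$. Then $\pi$ remains monomial, $m$ is replaced by $mF_j$ along $V$, and $(*)$ still holds. All $f-g_j$ are now monomials. If $m$ divides $f-g_j$, then
\[
(m)=\De(f-g_j)\subset(f-g_j)\subset(m).
\]
Therefore:
\begin{itemize}
\item[$(**)$] at each point, some $d\log(f-g_j)$ is a nonvanishing section of $\Omega_{X/B}$.
\end{itemize}

\smallskip
\emph{Step 3. The new target.} The function $t$ on $B\times\IP^1$ is pre-monomial over $B$, and $t-0\in\De t$. Apply to it the combinatorial blowings-up of Step 1, and then Step 2, with the same $P$. We get a sequence of ordinary blowings-up $B^+\to B\times\IP^1$, such that $B^+\to B$ is monomial and all $t-g_j$ are monomials on $B^+$.

Since $f=f-0$ is a monomial, $(\pi,f)$ becomes a morphism $X\to B\times\IP^1$ after combinatorial blowings-up of $X$. We lift it through the blowings-up that produce $B^+$, one at a time. The ideal of each centre is locally generated by functions that are invertible over
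\[
\big((B\setminus E)\times\IA^1\big)\setminus\{P=0\},
\]
and $X\setminus D$ maps into this set. So the ideal pulls back to an ideal generated by monomials, which we make principal by combinatorial blowings-up. We obtain a morphism of pairs $X'\to B^+$, and $(**)$ holds on $X'$.

The sheaf $\Omega_{B^+/B}$ is invertible, and the $d\log(t-g_j)$ are local sections of it. By $(**)$, its pull-back is a subbundle of $\Omega_{X'/B}$. Hence $X'\to B^+$ is monomial.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a transcendence basis $y_1,\dots,y_n$ of $\IK(Y)$, and regard the $y_k$ as rational functions on the disjoint union $M=X\sqcup Y$. After a modification, they are regular outside the divisor of $M$.

We claim that, for $k=0,\dots,n$, there are a modification $M_k$ of $M$, and a pair $B_k$ with a birational morphism to $(\IP^1)^k$, such that $(y_1,\dots,y_k)$ induces a monomial morphism $M_k\to B_k$. This is trivial for $k=0$. If it holds for some $k<n$, then $\De y_{k+1}\neq0$ on both components of $M_k$. Theorem \ref{thm:premon} and Proposition \ref{prop:II}, with $f=y_{k+1}$, give the claim for $k+1$.

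Apply Proposition \ref{prop:toric} to $M_n\to B_n$. We get modifications $X'\to X$ and $Y'\to Y$, and semistable morphisms $X'\to B$ and $Y'\to B$ with the same target.

Since $\dim Y'=\dim B$, the form \eqref{eq:ss} shows that $Y'\to B$ is \'etale, and that $E'$ is the preimage of the divisor of $B$. An automorphism of a point of $Y'$ with trivial image in $B$ acts trivially on the completed local ring. It is therefore trivial, because $Y'$ has trivial generic stabilizer. So $Y'\to B$ is representable, and hence finite and \'etale.

The rational map $\Phi$ defines a section of the finite \'etale morphism $X'\times_BY'\to X'$ over a dense open set. This section extends, because $X'$ is normal. We obtain a morphism $X'\to Y'$ whose composite with the \'etale morphism $Y'\to B$ is semistable. It is thus semistable itself.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
By induction on $m$, we can assume that $X_m\to\cdots\to X_1$ are monomial morphisms. Apply Theorem \ref{thm:main} to $X_1\dashrightarrow X_0$, and lift the resulting modification of $X_1$ successively to $X_2,\dots,X_m$, by Lemma \ref{lem:bc}. All morphisms of the chain are then monomial, and Proposition \ref{prop:toric} applies.
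\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
We have just seen that a semistable morphism of orbifolds of the same dimension is finite and \'etale. If it is birational, it is an isomorphism. So (1) and (2) follow from Theorem \ref{thm:main}. For (3), apply Theorem \ref{thm:chain} to dominant rational maps $X\dashrightarrow\IP^{n-1}\dashrightarrow\cdots\dashrightarrow\IP^0$. By \eqref{eq:ss}, the fibres of a semistable morphism of relative dimension one have at worst nodes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} S.S. Abhyankar, \textit{Simultaneous resolution for algebraic surfaces}, Amer. J. Math. \textbf{78} (1956), 761--790.

\bibitem{ABTW} D. Abramovich, A. Belotto da Silva, M. Temkin and J. W{\l}odarczyk, \textit{Principalization on logarithmically foliated orbifolds}, arXiv:2503.00926.

\bibitem{AK} D. Abramovich and K. Karu, \textit{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000), 241--273.

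\bibitem{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W{\l}odarczyk, \textit{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem{ATW} D. Abramovich, M. Temkin and J. W{\l}odarczyk, \textit{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory \textbf{18} (2024).

\bibitem{ATWrel} D. Abramovich, M. Temkin and J. W{\l}odarczyk, \textit{Relative desingularization and principalization of ideals}, arXiv:2003.03659.

\bibitem{ALT} K. Adiprasito, G. Liu and M. Temkin, \textit{Semistable reduction in characteristic 0}, arXiv:1810.03131.

\bibitem{AP} K. Adiprasito and I. Pak, \textit{All triangulations have a common stellar subdivision}, arXiv:2404.05930.

\bibitem{BB} A. Belotto da Silva and E. Bierstone, \textit{Monomialization of a quasianalytic morphism}, Ann. Sci. \'Ec. Norm. Sup\'er. (2023).

\bibitem{BM} E. Bierstone and P.D. Milman, \textit{Functoriality in resolution of singularities}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 609--639.

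\bibitem{BCS} L. Borisov, L. Chen and G. Smith, \textit{The orbifold Chow ring of toric Deligne--Mumford stacks}, J. Amer. Math. Soc. \textbf{18} (2005), 193--215.

\bibitem{C1} S.D. Cutkosky, \textit{Local monomialization and factorization of morphisms}, Ast\'erisque \textbf{260}, 1999.

\bibitem{C2} S.D. Cutkosky, \textit{Toroidalization of dominant morphisms of 3-folds}, Mem. Amer. Math. Soc. \textbf{190}, 2007.

\bibitem{dJ} A.J. de Jong, \textit{Smoothness, semi-stability and alterations}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{83} (1996), 51--93.

\bibitem{K} K. Kato, \textit{Toric singularities}, Amer. J. Math. \textbf{116} (1994), 1073--1099.

\bibitem{KM} J. Koll\'ar and S. Mori, \textit{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{McQ} M. McQuillan, \textit{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. \textbf{30} (2020), 858--909.

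\bibitem{Q} M.H. Quek, \textit{Logarithmic resolution via weighted toroidal blow-ups}, arXiv:2005.05939.

\bibitem{QR} M.H. Quek and D. Rydh, \textit{Weighted blow-ups}, preprint, 2022.

\bibitem{RG} M. Raynaud and L. Gruson, \textit{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem{S} A. Seidenberg, \textit{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966), 167--173.

\bibitem{TZ} Y. Tschinkel and Z. Zhang, \textit{Oda's conjecture in dimension 3}, arXiv:2612.15257.

\bibitem{W} J. W{\l}odarczyk, \textit{Functorial resolution by torus actions}, arXiv:2203.03090.

\end{thebibliography}

\end{document}
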